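\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{\mathsf{D}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Dbar}{\mathbf{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Brownian motion in a fluid with conservative noise]{Brownian motion and Fick's law in a Newtonian fluid with conservative noise}
\author{Claude}
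\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider infinitely many particles in $\R^d$, $d\ge3$, which obey Newton's equations with a smooth pair potential and exchange their velocities at random times. The exchange rate may be arbitrarily small, and mass, momentum and energy are conserved. We prove that in equilibrium, at any activity and temperature, the rescaled path of a tagged particle converges to a nondegenerate Brownian motion, and that a color carried by the particles obeys Fick's law. No low-density or weak-coupling limit is taken. The generator is not symmetric and satisfies no sector condition. We treat the corrector equation by a variational principle resembling the one used in the homogenization of parabolic equations. By duality the problem becomes a Liouville theorem, which we deduce from a Caccioppoli inequality for pairs of particles and from the fact that the fluid forgets which particle is which.
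\end{abstract}

\keywords{self-diffusion, tagged particle, conservative noise, stochastic homogenization}
\subjclass[2020]{60K35, 60F17, 82C22, 35B27}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal summary of results}
A molecule of a three-dimensional fluid in thermal equilibrium is expected to perform a Brownian motion on large scales. We prove this for particles of unit mass which move according to
\begin{equation}\label{e.newton}
\dot q_k=v_k,\qquad \dot v_k=F_k:=-\sum_{l\ne k}\nabla\phi(q_k-q_l),
\end{equation}
except that
\begin{equation}\label{e.noise}
\text{each pair $\{k,l\}$ exchanges its velocities at rate $\psi(q_k-q_l)$.}
\end{equation}
The exchanges do not displace any particle. They conserve momentum and energy, and they respect Galilean invariance. In particular, there is no friction and no heat bath.

For deterministic dynamics, the derivation of Brownian motion is a classical problem, for which we refer to~\cite{Spohn}. It has been carried out for hard points on the line~\cite{Harris,Spitzer}, for a heavy particle in an ideal gas~\cite{DGL}, for the periodic Lorentz gas~\cite{BS}, and for hard spheres in the Boltzmann--Grad limit~\cite{BGSR}. It is open for an interacting fluid in three dimensions at fixed density. Lebowitz and Spohn~\cite{LS} showed that Fick's law for such a fluid would follow if tagged particles were known to converge to independent Brownian motions.

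Since the derivation of the Euler equations by Olla, Varadhan and Yau~\cite{OVY}, a standard way to approach questions of this kind at fixed density has been to add a noise which acts only on velocities and respects the conservation laws. See also~\cite{LO}, and~\cite{FFL} for velocity exchanges in lattice systems. These works concern ergodicity and the Euler time scale, whereas self-diffusion takes place on the longer diffusive scale.

On that scale, the closest results that we know of concern interacting Brownian particles \cite{GP,DFGW,Osada,CFG}. These systems are overdamped and reversible, so that the theory of Kipnis and Varadhan~\cite{KV} applies. Nonreversible exclusion processes have been treated by means of a sector condition~\cite{Varadhan} or a graded sector condition~\cite{SVY}; see the monograph~\cite{KLO}. Neither is available here. The symmetric part of our generator vanishes on all functions of the positions, so it cannot control the Liouville operator, and an interacting Gibbs state has no convenient grading.

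The two main results of this paper are (i) an invariance principle for the tagged particle, with a finite and positive self-diffusion matrix (Theorem~\ref{t.BM}), and (ii) Fick's law (Theorem~\ref{t.Fick}). To our knowledge, they are the first such results for an interacting continuum fluid, at fixed density and in more than one dimension, whose dynamics conserves mass, momentum and energy. We assume no decay of correlations, so condensed phases are included.

A related difficulty arises in the work of Armstrong, Bordas and Mourrat~\cite{ABM} on parabolic equations whose coefficients are random in space and time. There too, the operator has a skew-symmetric part, namely $\partial_t$, which the symmetric part does not control. Following~\cite{BE,GT}, they make the flux an independent unknown, impose the conservation law as a constraint, and minimize the error in the constitutive relation. Convex duality, which brings in the time-reversed equation, shows that the minimum is zero. Our argument for the environment seen from the tagged particle can be put in a similar form. We do not use the renormalization argument of~\cite{ABM}, and we obtain no rate of convergence.

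In our setting, the minimum is zero provided that the time-reversed equation has no nontrivial solution with stationary gradient. We prove this Liouville theorem by comparing the values of a solution at \emph{two} particles of the same fluid, at a distance of order $R$. A Caccioppoli inequality shows that the gradient vanishes if the difference of these values is $o(R)$ in probability. The difficulty is to bound the difference, since the energy only measures increments along trajectories. For this we show that two nearby particles can, with positive probability, trade places while the rest of the infinite system ends up in \emph{exactly} the same state.

Several ingredients are borrowed. The admissible flux comes from a decomposition into forward and backward martingales, as in~\cite{LZ,SVY}. Testing an equation with a truncation of its solution is a familiar device for diffusions in incompressible flows~\cite{Oel}; see~\cite{KT,Toth} for central limit theorems in that setting without a sector condition. The percolation argument is that of~\cite{AP}, and the construction of the dynamics follows Lanford's use of stationarity~\cite{Lanford}.

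\subsection{Assumptions}
We fix $d\ge3$ and constants $\Lambda,\kappa<\infty$, and we choose units in which the temperature and the range of the potential are equal to one. A configuration is a set $\omega=\{(q_k,v_k)\}\subseteq\R^d\times\R^d$ with finitely many positions in each bounded set.

\begin{enumerate}
\item[(A1)] The potential $\phi\in C^2(\R^d)$ is even and vanishes outside the unit ball.
\item[(A2)] The rate $\psi\in C^1(\R^d)$ is even and satisfies
\[
\psi(x)\ge\Lambda^{-1}(1+|x|)^{-\kappa},\qquad \psi(x)+|\nabla\psi(x)|\le\Lambda(1+|x|)^{-3d-2}.
\]
\item[(A3)] The law $\mu$ of the initial configuration is invariant and ergodic under the translations of $\R^d$. The positions form a Gibbs point process, in the DLR sense, with potential $\phi$ and some activity $z>0$, and their $n$-point correlation functions are bounded by $\Lambda^n$. Given the positions, the velocities are independent standard Gaussian vectors.
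\end{enumerate}
For example, one may take $\psi(x)=\gamma(1+|x|^2)^{-\kappa/2}$ with any $\gamma>0$ and any $\kappa\ge3d+2$. If $\phi$ is superstable, then translation-invariant tempered Gibbs states exist at every activity and satisfy the bound on correlation functions~\cite[Section~5]{Ruelle}. Their ergodic components satisfy~(A3). We denote by $\rho>0$ the density of $\mu$.

To realize~\eqref{e.noise}, we give each pair $\{k,l\}$ an independent \emph{clock}, which is a Poisson process of unit intensity on $[0,\infty)^2$. A point $(t,y)$ of the clock triggers an exchange at time $t$ if its \emph{mark} $y$ is at most $\psi(q_k(t)-q_l(t))$. By Proposition~\ref{p.dynamics}, there is a unique adapted solution whose configuration $\omega_t$ has law $\mu$ at every time. It is Markovian and translation covariant, and its law is invariant under the reversal of time and velocities.

\subsection{Notation}
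We write $B_r$ for the open ball of radius $r$ about the origin, $e_1,\dots,e_d$ for the standard basis, and $\tau_x\omega$ for the configuration $\omega$ seen from the point $x$. We write $x\in\omega$ if $\omega$ has a particle at $x$. The constants $C,c>0$ may depend on the data in (A1)--(A3) and may change from line to line.

The law of the system is $\P$, and $\P_\omega$ is its law given $\omega_0=\omega$. The Palm measure $\P^0$ is defined by
\[
\E^0[G]:=\rho^{-1}\,\E\Big[\sum_{x\in\omega_0\cap[0,1)^d}G^x\Big],
\]
where $G^x$ is the value of the functional $G$ on the system seen from $x$. Under $\P^0$, one particle starts at the origin. We call it the \emph{tagged particle}, denote its position by $X_t$, and define the \emph{environment} $\eta_t:=\tau_{X_t}\omega_t$. The law of $\eta_0$ is $\mu^0$, and $\|\cdot\|$ is the norm of $L^2(\P^0)$.

Let $\T$ be the map which advances time by one unit and recenters at $X_1$. Stationarity in space and time gives the usual mass transport identities
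\begin{equation}\label{e.mtp}
\E^0[G\circ\T]=\E^0[G],\qquad
\E^0\Big[\sum_{x\in\omega_0}H(0,x)\Big]=\E^0\Big[\sum_{x\in\omega_0}H(x,0)\Big].
\end{equation}
Here $H(x,y)$ is any nonnegative or integrable translation-invariant functional of the system and of the two particles starting at $x$ and $y$. The first identity holds for every time shift, so $(\eta_t)$ is a stationary Markov process under $\P^0$.

We measure the crowding of a configuration by
\begin{equation}\label{e.Psi}
\Psi_R(\omega):=\sup_{x\in B_R}\sum_k(1+|x-q_k|)^{-d-1}.
\end{equation}
There is a constant $C_\phi$ such that $|F_k|\le C_\phi\Psi_R$ whenever $q_k\in B_R$.

\subsection{Statement of the main results}

\begin{theorem}[Brownian motion]\label{t.BM}
Assume {\rm(A1)--(A3)}. The limit
\[
\Dbar:=\lim_{t\to\infty}\frac1{2t}\,\E^0[X_t\otimes X_t]
\]
exists and is positive definite. Under $\P^0$, the process $(\ep X_{t/\ep^2})_{t\ge0}$ converges in law as $\ep\to0$, for the topology of locally uniform convergence, to a Brownian motion $W$ with covariance matrix $2\Dbar$.
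\end{theorem}

Since $X_t$ is the integral of the velocity, the first assertion says that the Green--Kubo integral of the symmetrized velocity autocorrelation converges in the sense of Ces\`aro.

The second result is a law of large numbers for the rescaled trajectories $q_k^\ep(t):=\ep q_k(t/\ep^2)$.

\begin{theorem}[Fick's law]\label{t.Fick}
Assume {\rm(A1)--(A3)}. Let $\Phi$ be a bounded continuous function on $C([0,\infty);\R^d)$ which vanishes on the paths starting outside some ball. Then
\[
\ep^d\sum_k\Phi(q_k^\ep)\longrightarrow\rho\int_{\R^d}E\big[\Phi(x+W)\big]\,dx\qquad\text{in }L^2(\P).
\]
In particular, for $c_0,f\in C_c(\R^d)$ and $t\ge0$,
\[
\ep^d\sum_kc_0(q_k^\ep(0))\,f(q_k^\ep(t))\longrightarrow\rho\int_{\R^d}c(t,x)f(x)\,dx\qquad\text{in }L^2(\P),
\]
where $c$ is the bounded solution of $\partial_tc=\nabla\cdot(\Dbar\nabla c)$ with $c(0,\cdot)=c_0$.
\end{theorem}

We comment on the limits of these results. The condition $d\ge3$ is used only in Proposition~\ref{p.flux}. It is not expected to be removable, because of the long-time tails of planar fluids~\cite{AW}. Our proof needs the lower bound on $\psi$ and the boundedness of the pair force, so it covers neither a noise of finite range nor a singular potential. It gives no information on the deterministic case $\psi=0$.

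\subsection{Outline of the paper}
Section~\ref{s.var} sets up the variational problem and shows that its constraint can be satisfied. Section~\ref{s.ineq} contains the inequality which plays the role of ellipticity. The Liouville theorem is proved in Section~\ref{s.liouville}, and the main results are deduced in Section~\ref{s.main}. The equilibrium estimates and the construction of the dynamics are in Appendix~\ref{s.app}, which does not depend on Sections~\ref{s.var}--\ref{s.main}.

\section{Variational structure}\label{s.var}

\subsection{Variational formulation of the corrector equation}
Let $\cH\subseteq L^2(\P^0)$ be the space of functionals of the trajectories on the time interval $[0,1]$. For $u\in L^2(\mu^0)$ and $g\in\cH$, we define
\[
\D u:=u(\eta_1)-u(\eta_0),\qquad
\dv g(\eta):=\E^0[g\,|\,\eta_0=\eta]-\E^0[g\,|\,\eta_1=\eta],
\]
so that
\begin{equation}\label{e.ibp}
\E^0[g\,\D u]=-\int u\,\dv g\,d\mu^0 .
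\end{equation}
Let $\cC$ be the closure in $\cH$ of the range of $\D$. By~\eqref{e.ibp}, the kernel of $\dv$ is $\cC^\perp$.

Let $Q$ be the transition operator of the chain $(\eta_n)$. Since $-\dv(u(\eta_1))=u-Qu$, the corrector equation $u-Qu=V$ splits into the conservation law $-\dv g=V$ and the constitutive relation $g=u(\eta_1)$. In analogy with~\cite[Section~2.1]{ABM}, we set
\[
\cJ[u,V]:=\inf\Big\{\tfrac12\|g-u(\eta_1)\|^2\ :\ g\in\cH,\ -\dv g=V\Big\}.
\]
The dual variables are the gradients of solutions of the time-reversed equation,
\[
\cS:=\big\{\xi\in\cC\ :\ \E^0[\xi\,|\,\eta_1]=0\big\}.
\]

\begin{lemma}[Duality]\label{l.duality}
Suppose that $V\in L^2(\mu^0)$ satisfies $|\int Vu\,d\mu^0|\le C\|\D u\|$ for every $u\in L^2(\mu^0)$. Then there exists $g_V\in\cC$ with $-\dv g_V=V$, and
\[
\inf_{u\in L^2(\mu^0)}\cJ[u,V]=\sup_{\xi\in\cS}\Big(\E^0[g_V\xi]-\tfrac12\|\xi\|^2\Big).
\]
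\end{lemma}

\begin{proof}
The existence of $g_V$ follows from the Riesz representation theorem and~\eqref{e.ibp}. The admissible fluxes form the set $g_V+\cC^\perp$. The left side is thus half the squared distance from $g_V$ to the subspace $\cC^\perp+\{u(\eta_1):u\in L^2(\mu^0)\}$, whose orthogonal complement is~$\cS$.
\end{proof}

The next lemma shows that a small error in the flux has a small effect on the diffusive scale. We define a seminorm on $\cH$, with values in $[0,\infty]$, by
\[
\cN(g):=\limsup_{n\to\infty}\,n^{-\frac12}\Big\|\max_{k\le n}\Big|\sum_{j=0}^{k-1}g\circ\T^j\Big|\Big\|.
\]

\begin{lemma}\label{l.N}
For $u\in L^2(\mu^0)$ and $g\in\cH$, we have $\cN(\D u)=0$ and $\cN(\dv g(\eta_0))\le6\|g\|$. If $\E^0[g\,|\,\eta_0]=0$, then $\|g\|\le\cN(g)\le2\|g\|$.
\end{lemma}

\begin{proof}
The maximum of $n$ identically distributed, square integrable variables is $o(\sqrt n)$ in $L^2$. This gives the first claim. The last claim is Doob's inequality.

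For the second, write $g_i(\eta):=\E^0[g\,|\,\eta_i=\eta]$, so that
\[
\dv g(\eta_0)=-(g-g_0(\eta_0))+(g-g_1(\eta_1))+\D g_1 .
\]
The first term has seminorm at most $2\|g\|$. By the Markov property, the shifts of the second term are martingale differences in reversed time. Doob's inequality bounds its seminorm by $4\|g\|$.
\end{proof}

\subsection{Existence of an admissible flux}
We next verify the hypothesis of Lemma~\ref{l.duality} for the drift of the tagged particle. The idea is that the exchanges can carry its momentum to infinity at a finite cost.

\begin{proposition}\label{p.flux}
For every $u\in L^2(\mu^0)$, we have $\big|\E^0[u(\eta_0)X_1]\big|\le C\|\D u\|$.
\end{proposition}

\begin{proof}
\emph{Step 1. Flows on the particles.} Let $\pi_n$ be the law of simple random walk on $\Z^d$ after $n$ steps. Put $\Gamma_n:=\sum_{m<n}\pi_m$ and, for neighbors $x,y\in\Z^d$, put $\iota_n(x,y):=(\Gamma_n(x)-\Gamma_n(y))/2d$. This flow has finite support and divergence $\1_{\{0\}}-\pi_n$. Since $d\ge3$, we have $\sum\iota_n^2\le C\Gamma_n(0)\le C$.

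Given an environment, let $k(x)$ be the particle nearest to $x\in\Z^d$, with ties broken lexicographically. Thus $k(0)$ is the tagged particle. Let $n_x$ be the number of $y\in\Z^d$ with $k(y)=k(x)$. If $k(y)=k(x)$, then one of the balls of radius $|x-y|/2$ about $x$ and $y$ is empty. By Lemma~\ref{l.static}, all moments of $n_x$ and of $|q_{k(x)}-x|$ under $\P^0$ are therefore bounded uniformly in~$x$.

For particles $k\neq l$, let $I_n(k,l)$ be the sum of $\iota_n(x,y)$ over the edges with $k(x)=k$ and $k(y)=l$. This antisymmetric function depends only on the positions. By the Cauchy--Schwarz inequality and the lower bound on $\psi$,
\begin{equation}\label{e.flowenergy}
\E^0\Big[\sum_{\{k,l\}}\frac{I_n(k,l)^2}{\psi(q_k-q_l)}\Big]
\le C\sum_{x\sim y}\iota_n(x,y)^2\,\E^0\big[n_x(1+|q_{k(x)}-q_{k(y)}|)^\kappa\big]\le C .
\end{equation}
Moreover,
\[
V_n:=\sum_{\{k,l\}}I_n(k,l)(v_k-v_l)=v_{k(0)}-\sum_x\pi_n(x)v_{k(x)} .
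\]
The velocities are independent and centered, so the second moment of the last sum is at most $C\sum_x\pi_n(x)^2\,\E^0[n_x]$, which tends to zero. Hence $Z_n:=\int_0^1V_n(\eta_t)\,dt$ converges to $X_1$ in $L^2(\P^0)$.

\smallskip
\emph{Step 2. Time reversal.} Define
\[
J_n:=\sum_{(t,\{k,l\})}\frac{I_n(k,l)}{\psi(q_k(t)-q_l(t))}\,\big(v_k(t-)-v_l(t-)\big),
\]
where the sum runs over the exchanges during $[0,1]$ and $I_n$ is evaluated in the environment $\eta_t$. The compensator of $J_n$ is $Z_n$. Thus $\E^0[J_n-Z_n\,|\,\eta_0]=0$, and $\|J_n-Z_n\|\le C$ by~\eqref{e.flowenergy}.

The measure $\P^0$ is preserved if we run the trajectories backward from time $1$, reverse the velocities, and recenter at $X_1$. This map changes the sign of $Z_n$. It leaves $J_n$ unchanged, because an exchange reverses the sign of $v_k-v_l$. Hence $\E^0[J_n+Z_n\,|\,\eta_1]=0$ and $\|J_n+Z_n\|\le C$. We conclude that
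\[
2\,\E^0[u(\eta_0)Z_n]=\E^0[u(\eta_0)(J_n+Z_n)]=-\E^0[(J_n+Z_n)\,\D u].
\]
The proposition follows by letting $n\to\infty$.
\end{proof}

\section{A functional inequality}\label{s.ineq}

This section shows that a function which varies little along trajectories also varies little from one particle to another.

\begin{proposition}[Lipschitz estimate in measure]\label{p.lip}
For every $\ep>0$ there exists $C_\ep<\infty$ such that, for every bounded measurable $u$, $p\in\R^d$ and $R\ge1$,
\[
\E^0\Big[\#\big\{x\in\eta_0\cap B_R:\ |p\cdot x+u(\tau_x\eta_0)-u(\eta_0)|>C_\ep R\,\|p\cdot X_1+\D u\|\big\}\Big]\le\ep R^d .
\]
\end{proposition}

\subsection{Exchanging two particles}
The \emph{overlap} of two finite measures is the total mass of their minimum. For particles $i,j$ of $\omega$, let $o(i,j)$ be the overlap of the laws under $\P_\omega$ of
\[
(\omega_1,q_i(1))\qquad\text{and}\qquad(\omega_1,q_j(1)).
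\]
It is essential here that $\omega_1$ carries no labels. Let $o_r(\omega)$ be the minimum of $o(i,j)$ over the pairs in $B_r$, with $o_r=1$ if there is no such pair. Finally, set
\[
G(\omega):=\sum_k(1+|v_k|)e^{-|q_k|}.
\]

\begin{lemma}\label{l.overlap}
For all $r,K\ge2$, we have $\E\big[o_r^{-8}\,\1_{\{G\le K\}}\big]<\infty$.
\end{lemma}

The proof uses a maneuver at a high speed $w$, with velocities borrowed from distant particles. The maneuver has probability at least $e^{-Cw^2}$. It is so brief that the rest of the fluid is far less likely than this to interfere.

\begin{proof}
We find a constant $C_2$ such that, for all large $w$,
\begin{equation}\label{e.overlaptail}
\P\big[G\le K,\ o_r<e^{-2C_2w^2}\big]\le Ce^{-20C_2w^2}.
\end{equation}
This implies the lemma. The overlap is upper semicontinuous for weak convergence. By Proposition~\ref{p.dynamics} and Fatou's lemma, it is thus enough to prove~\eqref{e.overlaptail} for the cut-off dynamics~\eqref{e.cutoff}, uniformly over cut-off radii which are large in terms of $w$. That dynamics is a deterministic function of $\omega$ and the clocks. By the Markov property, the overlap is nondecreasing in time, so we may replace the final time $1$ by $t_*:=(d+1)/w$.

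\smallskip
\emph{Step 1. Typical configurations.} Set
\[
h:=10r,\qquad b:=2(d+2)h,\qquad n_0:=\lceil Ke^b\rceil+2,\qquad R:=e^{C_1w^2}.
\]
We choose, in this order, a small $\delta>0$ depending on $(d,r)$, the constants $C_1$ and $C_2$, and a large $A\ge2b$. The speed $w$ is large in terms of all of them, and the cut-off radius exceeds $2R$.

For $\nu\in\{3be_1,\pm he_1,\dots,\pm he_d\}$, a \emph{donor of type $\nu$} is a particle which starts in $B_R\setminus B_{R/2}$ with $|v/w-\nu|\le\delta$. We call an evolution \emph{tame} if
\begin{equation}\label{e.tame}
\sup_{t\le t_*}|q_k(t)-q_k(0)|\le A\Big(1+\frac{|q_k(0)|}R\Big)\ \text{ for every }k,
\qquad C_\phi\int_0^{t_*}\Psi_{2R}(\omega_t)\,dt\le\delta w .
\end{equation}
By Lemma~\ref{l.apriori}, for every $\lambda>0$, the probability that it is not tame is at most $CR^de^{-cA^2w^2}+C_\lambda R^de^{-\lambda w^2}$. We call $\omega$ \emph{typical} if
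\begin{enumerate}
\item[(a)] it contains at least $n_0$ donors of each type;
\item[(b)] $\Psi_R(\omega)\le w^2$;
\item[(c)] $\P_\omega[\text{the evolution is not tame}]\le e^{-2C_2w^2}$.
\end{enumerate}
By Lemma~\ref{l.static}, the annulus contains at least $cR^d$ particles, except with probability $Ce^{-cR^d}$. Each of them, independently, has a given type with probability at least $e^{-Cw^2}$. We can thus fix $C_1$ so that (a) fails with probability at most $C\exp(-e^{w^2})$. Property~(b) is controlled by~\eqref{e.Psimoment}, and (c) by Markov's inequality. Whatever the value of $C_2$, we can therefore choose $A$ so that $\omega$ is typical except with probability $Ce^{-20C_2w^2}$.

From now on we fix a typical $\omega$ with $G(\omega)\le K$, and two particles $i\neq j$ in $B_r$. We must show that $o(i,j)\ge e^{-2C_2w^2}$.

\smallskip
\emph{Step 2. Prescribing the clocks.} We measure time in units of $1/w$ and velocity in units of~$w$, so that the time interval is $[0,d+1]$. We prescribe the following exchanges, each with a different donor.
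\begin{itemize}
\item During $(0,\delta)$, particle $i$ exchanges with a donor of type $he_d$. Every particle other than $i,j$ which starts in $B_b$ exchanges with a donor of type $3be_1$.
\item During $(\alpha,\alpha+\delta)$, for $\alpha=1,\dots,d$, particle $i$ exchanges with a donor of type $he_\alpha$, and particle $j$ with a donor of type $-he_\alpha$.
\end{itemize}
There are enough donors, since $B_b$ contains at most $Ke^b$ particles.

A particle is \emph{watched} if it is one of the chosen donors or starts in $B_{b+2A}$. There are at most $C_A$ watched particles. Those which are not donors have initial speed at most $Ke^{b+2A}/w\le\delta$. Under the first bound in~\eqref{e.tame}, the inequality~\eqref{e.separation} shows that the exchange rate of a watched particle $k$ with any particle $l$ stays below
\[
y_{kl}:=C_A(1+|q_k(0)-q_l(0)|)^{-d-1}.
\]

Let $\mathcal A$ be the following event for the clocks other than that of $\{i,j\}$. Each prescribed pair has exactly one point with mark below $y_{kl}$; this point lies in the prescribed time window and has mark below $\inf_{B_{4R}}\psi$. No other pair containing a watched particle has a point with mark below $y_{kl}$. On $\mathcal A$, in a tame evolution, the watched particles make the prescribed exchanges and no others, apart from exchanges between $i$ and~$j$. By (A2) and (b),
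\[
\P_\omega[\mathcal A]\ge\big(c\delta w^{-1}R^{-\kappa}\big)^{n_0+2d}\,e^{-C_Aw}\ge e^{-C_2w^2}.
\]
This defines $C_2$, which does not depend on $A$.

We now prescribe the clock of $\{i,j\}$. Put $Y:=q_i-q_j$ and define $s^\pm\in\R^d$ by
\begin{equation}\label{e.spm}
Y(0)+he_d+2h\sum_{\alpha=1}^d(2s_\alpha^\pm-1)e_\alpha=\pm he_1 .
\end{equation}
Since $|Y(0)|\le h/5$, we have $s^\pm\in[\frac15,\frac45]^d$. Let $S^\pm:=s^\pm+[-\frac1{100},\frac1{100}]^d$. We consider only the points of the clock with mark below $\Lambda$, as the others have no effect.

Let $\mathcal B^+$ be the event that there are exactly $d$ such points, at times $\alpha+s_\alpha$ with $s\in S^+$. Let $\mathcal B^-$ be the event that there are exactly $d+1$ of them, at times $\alpha+s_\alpha$ with $s\in S^-$ and at a time $\sigma\in(d+1-\delta,d+1)$. In both events we require the marks to be below $\inf_{B_{2b}}\psi$. On $\mathcal B^\pm$, the vector $s$ has density at least $cw^{-d-1}$ on $S^\pm$.

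Call a realization of the other clocks \emph{successful} if it belongs to $\mathcal A$ and if, given this realization, there is a positive probability that $\mathcal B^+$ holds and the evolution is tame. By~(c),
\begin{equation}\label{e.success}
\P_\omega[\text{successful}]\ge\P_\omega[\mathcal A]-\frac{e^{-2C_2w^2}}{\P_\omega[\mathcal B^+]}\ge\tfrac12e^{-C_2w^2}.
\end{equation}

\smallskip
\emph{Step 3. The other particles do not feel the choice of $s$.} Fix a successful realization, and complete it by a clock in $\mathcal B^+$ for which the evolution is tame. We call this the reference evolution. By~\eqref{e.tame}, the forces change the velocity of each watched particle by at most $\delta$ in total. In what follows, $O(\delta)$ has a constant depending only on $(d,r)$.

The particles which receive a velocity of type $3be_1$ are outside $B_b$ from time $1$ on. The particles which start in $B_{b+2A}\setminus B_b$ move by $O(\delta)$. Those which start outside $B_{b+2A}$ never enter $B_b$, by~\eqref{e.tame}. Hence no particle other than $i,j$ visits $B_{b-1}$ during $[1,d+1]$.

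The particles $i$ and $j$ have speed at most $h+O(\delta)$, so they stay in $B_{b-3}$. We have $Y(1)=Y(0)+he_d+O(\delta)$. During $[\alpha,\alpha+1]$, up to $O(\delta)$, only the coordinate $Y_\alpha$ changes, and its total change is $2h(2s_\alpha-1)$. Therefore
\begin{equation}\label{e.apart}
Y_d\ge h/2\ \text{ during }[1,d],\qquad |Y_1|\ge h/2\ \text{ during }[d,d+1].
\end{equation}
Thus, from time $1$ on, the particles $i$ and $j$ neither feel nor exert any force. Denote by $\nu_\alpha$ and $\nu'_\alpha$ the exact velocities which they receive during $(\alpha,\alpha+\delta)$.

Now replace the clock of $\{i,j\}$ by any element of $\mathcal B^+\cup\mathcal B^-$. Keep the trajectories of all other particles. From time $1$ on, let $i$ and $j$ fly freely between their exchanges, with the mutual exchanges at the new times. We claim that this is the evolution for the new clock.

Indeed, $i$ and $j$ still stay in $B_{b-3}$, and~\eqref{e.apart} still holds by~\eqref{e.spm}. So all forces are unchanged. The first bound in~\eqref{e.tame} still holds since $A\geq 2b$, so the same exchanges with other particles take place. Finally, for $\alpha<d$, the velocities which $i$ and $j$ hand to the donors during $(\alpha+1,\alpha+1+\delta)$ are $\nu'_\alpha$ and $\nu_\alpha$, whatever the value of $s$. This proves the claim.

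\smallskip
\emph{Step 4. The overlap.} We keep the successful realization fixed. The final value of $q_i+q_j$ is the same for all clocks in $\mathcal B^+\cup\mathcal B^-$. The final value of $Y$ is an affine function of $s$, for each fixed $\sigma$ in the case of $\mathcal B^-$. Its partial derivatives are
\[
2(\nu_\alpha-\nu'_\alpha)=4he_\alpha+O(\delta),
\]
and its value at $s^\pm$ is $\pm he_1+O(\delta)$. Hence, on $\mathcal B^\pm$, the final value of $Y$ has density at least $cw^{-d-1}$ on the ball $\pm he_1+B_{h/50}$.

The final velocities of $(i,j)$ are $(\nu'_d,\nu_d)$ on $\mathcal B^+$ and $(\nu_d,\nu'_d)$ on $\mathcal B^-$. So the outcome $Y=y$ on $\mathcal B^+$ and the outcome $Y=-y$ on $\mathcal B^-$ give the same unlabeled configuration, with $i$ in the first occupying the place of $j$ in the second. The overlap of the conditional laws is therefore at least $cw^{-d-1}$.

The overlap of two mixtures is at least the mixture of the overlaps. By~\eqref{e.success},
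\[
o(i,j)\ge cw^{-d-1}e^{-C_2w^2}\ge e^{-2C_2w^2}.\qedhere
\]
\end{proof}

\subsection{Chaining}
Lemma~\ref{l.overlap} says nothing about crowded regions, and empty regions contain no particle to compare with. We go around both.

\begin{proof}[Proof of Proposition~\ref{p.lip}]
Write $\mathcal E:=\|p\cdot X_1+\D u\|$ and $U_k:=p\cdot q_k+u(\tau_{q_k}\omega)$. Let $f_k$ be the expectation under $\P_\omega$ of the absolute change of $U_k$ between times $0$ and $1$. Integrating the triangle inequality against the minimum of the two laws which define $o(k,l)$, we get
\begin{equation}\label{e.link}
o(k,l)\,|U_k-U_l|\le f_k+f_l .
\end{equation}
By Jensen's inequality, $\E[\sum_{q_k\in B}f_k^2]\le\rho|B|\,\mathcal E^2$ for every ball $B$.

\smallskip
\emph{Step 1. Good sites.} Let $a$ be an integer and let $K\geq 2$. Call $y\in\Z^d$ \emph{good} if the cube $\square_y:=ay+[0,a)^d$ contains a particle and $G(\tau_{ay}\omega)\le K$, and \emph{bad} otherwise. For a finite set $\Gamma\subseteq\Z^d$, the bound~\eqref{e.laplace} gives
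\[
\E\Big[\exp\Big(\sum_{y\in\Gamma}G(\tau_{ay}\omega)\Big)\Big]\le e^{C|\Gamma|}.
\]
If all sites of $\Gamma$ are bad, then at least half of them are bad for the same reason. Using also~\eqref{e.void}, we see that for any $\gamma>0$ we can choose $a$ and $K$ so that
\begin{equation}\label{e.peierls}
\P[\text{all sites of }\Gamma\text{ are bad}]\le\gamma^{|\Gamma|}\qquad\text{for every finite }\Gamma.
\end{equation}

Take $r:=2a\sqrt d$ and define
\[
W_y:=\1_{\{y\text{ good}\}}\;o_r(\tau_{ay}\omega)^{-1}\sum_{q_k\in ay+B_r}f_k .
\]
By~\eqref{e.link}, if $y$ is good, then $W_y$ bounds the oscillation of $U$ over the particles of $\square_y$ and the adjacent cubes. The last sum is at most $N^{1/2}(\sum f_k^2)^{1/2}$, where $N$ is the number of its terms. Lemma~\ref{l.overlap} and H\"older's inequality, with exponents $8$, $8$ and $2$, give
\begin{equation}\label{e.W}
\|W_y\|_{L^{4/3}(\P)}\le C_\gamma\,\mathcal E .
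\end{equation}

\smallskip
\emph{Step 2. Paths.} A \emph{cluster} is a connected component of the bad sites for $\ell^\infty$-adjacency. By~\eqref{e.peierls}, for small $\gamma$ the size of the cluster of a site has an exponential tail. A good site is \emph{exposed} if, for every cluster, it lies in the infinite nearest-neighbor component of the complement of that cluster. A given site fails to be exposed with probability at most $\sum_{n\geq 1}Cn^d(C\gamma)^n\le C\gamma$.

We use the following fact~\cite[Lemma~2.23]{Kesten}, see also~\cite{Timar}. If $\Gamma$ is finite and $\ell^\infty$-connected, then the sites which are $\ell^\infty$-adjacent to $\Gamma$ and lie in the infinite nearest-neighbor component of $\Z^d\setminus\Gamma$ form a nearest-neighbor connected set.

Fix $y\in\Z^d$ and a shortest lattice path $\pi$ from $0$ to $y$. Let $\Pi$ be the set of good sites which lie on $\pi$ or are $\ell^\infty$-adjacent to a cluster meeting $\pi$. If $0$ and $y$ are exposed, then they are joined by a nearest-neighbor path in $\Pi$. Indeed, follow $\pi$ and, whenever it is about to enter a cluster, use the fact above to reach the site which follows its last visit to that cluster.

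Since $\P[y'\in\Pi]\le Ce^{-c\dist(y',\pi)}$, the bound~\eqref{e.W} yields
\[
\E\Big[\sum_{y'\in\Pi}W_{y'}\Big]\le C_\gamma\,\mathcal E\sum_{y'}\P[y'\in\Pi]^{\frac14}\le C_\gamma(1+|y|)\,\mathcal E .
\]
By Markov's inequality, after enlarging $C_\gamma$, the oscillation of $U$ over the particles of $\square_0\cup\square_y$ exceeds $C_\gamma(1+|y|)\mathcal E$ with probability at most $C\gamma$.

\smallskip
\emph{Step 3. Conclusion.} By the definition of $\P^0$, the expectation in the proposition counts pairs of particles, the first in $[0,1)^d$ and the second in one of at most $CR^d$ unit lattice cubes. The number of particles in a unit cube has a finite fourth moment. By Step~2 and H\"older's inequality, the expectation is at most $C\gamma^{1/2}R^d$ once $C_\ep$ is a large multiple of $C_\gamma$. Here $C$ does not depend on $\gamma$, and we choose $\gamma$ so that $C\gamma^{1/2}\le\ep$.
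\end{proof}

\section{The Liouville theorem}\label{s.liouville}

We can now show that the dual problem in Lemma~\ref{l.duality} is trivial.

\begin{theorem}\label{t.liouville}
We have $\cS=\{0\}$.
\end{theorem}

\begin{proof}
Let $\xi\in\cS$, and choose bounded functions $u_n$ with $\D u_n\to\xi$. Note that $\E^0[\xi]=0$. For $x\in\eta_0$, let
\[
x^+:=x+X_1^x-X_1\in\eta_1
\]
be the position at time $1$, relative to the tagged particle, of the particle starting at $x$.

\smallskip
\emph{Step 1. A sublinear potential.} Set $\theta_n(\eta,x):=u_n(\tau_x\eta)-u_n(\eta)$. By Proposition~\ref{p.lip}, applied to $u_n-u_{n'}$ with $p=0$, this sequence is Cauchy in measure for each of the measures $\E^0[\sum_{x\in\eta_0\cap B_R}\,\cdot\,]$. Along a subsequence, it converges almost everywhere to a function $\theta(\eta,x)$. We abbreviate $\theta:=\theta(\eta_0,x)$ and $\theta^+:=\theta(\eta_1,x^+)$. By~\eqref{e.mtp}, we may pass to the limit in the identities satisfied by $\theta_n$. Thus $\theta$ and $\theta^+$ change sign when the two particles exchange roles, and
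\begin{equation}\label{e.cocycle}
\theta^+-\theta=\xi^x-\xi .
\end{equation}

By Fatou's lemma, the expected number of $x\in\eta_0\cap B_R$ with $|\theta-\theta_n|>C_\ep R\|\xi-\D u_n\|$ is at most $\ep R^d$. Each $\theta_n$ is bounded. Choosing $\ep$ small, then $n$ large, and then $R$ large, we obtain
\begin{equation}\label{e.sublinear}
\lim_{R\to\infty}R^{-d}\,\E^0\big[\#\{x\in\eta_0\cap B_{2R}:|\theta|>\delta R\}\big]=0\qquad\text{for every }\delta>0 .
\end{equation}

\smallskip
\emph{Step 2. An identity for pairs of particles.} We have no integrability for $\theta$, so we work with a bounded function of it. Fix $\delta\in(0,1)$ and set
\[
L:=\delta R,\qquad\beta(s):=L^2\big(1-\cos(s/L)\big).
\]
Fix an even function $\chi\in C_c^\infty(B_2)$ with $\chi\ge0$ and $\rho\int\chi=1$. Write $\zeta:=\chi(x/R)$, $\zeta^+:=\chi(x^+/R)$ and
\[
\langle H\rangle:=R^{-d}\,\E^0\Big[\sum_{x\in\eta_0}H\Big].
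\]
The first identity in~\eqref{e.mtp} gives $\langle\zeta^+\beta(\theta^+)\rangle=\langle\zeta\beta(\theta)\rangle$, that is,
\begin{equation}\label{e.identity}
\big\langle\zeta^+\big(\beta(\theta)-\beta(\theta^+)\big)\big\rangle=\big\langle(\zeta^+-\zeta)\,\beta(\theta)\big\rangle .
\end{equation}

Let $N$ and $N^+$ be the numbers of particles of $\eta_0$ and $\eta_1$ in $B_{4R}$. They have the same law. By Lemma~\ref{l.static}, there is a constant $C_0$ such that
\begin{equation}\label{e.Ntail}
\big\|N\,\1_{\{N>C_0R^d\}}\big\|\le Ce^{-cR^d}.
\end{equation}
In the next two steps, $o(1)$ refers to the limit $R\to\infty$ with $\delta$ fixed.

\smallskip
\emph{Step 3. The left side of~\eqref{e.identity} converges to $\|\xi\|^2$.} By~\eqref{e.cocycle} and Taylor's formula,
\[
\beta(\theta)-\beta(\theta^+)=-\beta'(\theta^+)(\xi^x-\xi)+\mathcal R,\qquad
\mathcal R=\tfrac12(\xi^x-\xi)^2\cos(\tilde\theta/L),
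\]
for some $\tilde\theta$ between $\theta$ and $\theta^+$. We also have $|\mathcal R|\le2L|\xi^x-\xi|$.

The sum $\sum_x\zeta^+\beta'(\theta^+)$ is a square integrable function of $\eta_1$. Since $\xi\in\cS$, we get $\langle\zeta^+\beta'(\theta^+)\xi\rangle=0$. Exchanging the roles of the two particles, we get $\langle\zeta^+\beta'(\theta^+)\xi^x\rangle=0$ as well. The left side of~\eqref{e.identity} is therefore $\langle\zeta^+\mathcal R\rangle$.

Let $M\geq 1$ and $E_M:=\{|\xi|\le M,\ |\xi^x|\le M\}$. By~\eqref{e.mtp} and~\eqref{e.Ntail},
\[
\big\langle\zeta^+|\mathcal R|\1_{E_M^c}\big\rangle
\le CR^{-d}\,\E^0\big[N^+\min(\xi^2,L|\xi|)\1_{\{|\xi|>M\}}\big]
\le C\,\E^0\big[\xi^2\1_{\{|\xi|>M\}}\big]+o(1).
\]
On $E_M$ we have $|\tilde\theta-\theta^+|\le2M$. By~\eqref{e.sublinear}, applied at time $1$, we may thus replace the cosine by $1$ at a cost of $o(1)$. We may then replace $\zeta^+$ by $\zeta$, since $\langle|\zeta^+-\zeta|\rangle\le C/R$.

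The system is ergodic under spatial translations, by Proposition~\ref{p.dynamics}. So $R^{-d}\sum_x\zeta H^x$ converges to $\E^0[H]$ in $L^1(\P^0)$ for every bounded functional $H$. Expanding the square, we find that
\[
\big\langle\zeta^+\mathcal R\1_{E_M}\big\rangle\longrightarrow
\P^0[|\xi|\le M]\;\E^0\big[\xi^2\1_{\{|\xi|\le M\}}\big]-\E^0\big[\xi\1_{\{|\xi|\le M\}}\big]^2 .
\]
The claim follows by letting $M\to\infty$.

\smallskip
\emph{Step 4. The right side of~\eqref{e.identity} is at most $C(\delta\|\xi\|+\delta^2)+o(1)$.} We have
\[
\zeta^+-\zeta=R^{-1}\nabla\chi(x/R)\cdot(X_1^x-X_1)+O\Big(R^{-2}\big(|X_1^x|^2+|X_1|^2\big)\big(\1_{\{|x|<2R\}}+\1_{\{|x^+|<2R\}}\big)\Big).
\]
The variable $X_1$ has all moments, because the velocity of the tagged particle is Gaussian at each time. As $0\le\beta\le2L^2$, the error term contributes at most $C\delta^2$, by~\eqref{e.mtp}.

Since $\nabla\chi$ is odd and $\beta$ is even, the terms with $X_1^x$ and with $-X_1$ contribute equally. Their total is
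\[
-2R^{-d-1}\,\E^0[f(\eta_0)\cdot X_1],\qquad\text{where}\qquad
f(\eta):=\sum_{x\in\eta}\nabla\chi(x/R)\,\beta(\theta(\eta,x)).
\]
By Proposition~\ref{p.flux}, this is at most $CR^{-d-1}\|\D f\|$.

To estimate $\D f$, we follow each particle:
\[
\D f=\sum_{x\in\eta_0}\Big(\nabla\chi(x^+/R)\beta(\theta^+)-\nabla\chi(x/R)\beta(\theta)\Big).
\]
A term vanishes unless $|x|<2R$ or $|x^+|<2R$. By~\eqref{e.cocycle}, its norm is at most $C(Z+Z^x)$, where
\[
Z:=\min\big(L^2,\ L|\xi|+L^2R^{-1}|X_1|\big).
\]
The Cauchy--Schwarz inequality gives $\big(\sum_{|x|<2R}Z^x\big)^2\le\sum_{|x|<2R}(NZ^2)^x$. By~\eqref{e.mtp}, the expectation of the right side is at most $\E^0[N^2Z^2]$. The same argument applies to the sum over $|x^+|<2R$, with $N^+$ in place of $N$. Using~\eqref{e.Ntail} and $Z\le L^2$, we obtain
\[
\|\D f\|\le C\|(N+N^+)Z\|\le CR^d\big(L\|\xi\|+L^2R^{-1}\big)+o(1).
\]
This proves the claim of this step.

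\smallskip
Steps 3 and 4 give the Caccioppoli inequality $\|\xi\|^2\le C(\delta\|\xi\|+\delta^2)$, where $C$ does not depend on $\delta$. Since $\delta$ is arbitrary, $\xi=0$.
\end{proof}

\section{The invariance principle and Fick's law}\label{s.main}

\subsection{The proof of Theorem~\ref{t.BM}}

\begin{proof}[Proof of Theorem~\ref{t.BM}]
\emph{Step 1. Martingale approximation.} We show that there exists $m\in\cH^d$ such that, for every $p\in\R^d$,
\begin{equation}\label{e.mart}
\E^0[m\,|\,\eta_0]=0,\qquad\cN\big(p\cdot(X_1-m)\big)=0,\qquad p\cdot(X_1-m)\in\cC .
\end{equation}
It suffices to treat each basis vector $p$. Let $V(\eta):=\E^0[p\cdot X_1\,|\,\eta_0=\eta]$. By Proposition~\ref{p.flux}, Lemma~\ref{l.duality} and Theorem~\ref{t.liouville},
\[
\inf_u\cJ[u,V]=0 .
\]
Hence there exist $u_n\in L^2(\mu^0)$ and $g_n\in\cH$ with $\|g_n\|\to0$ and $V=u_n-Qu_n-\dv g_n$. Define
\[
m_n:=p\cdot X_1-V(\eta_0)+u_n(\eta_1)-Qu_n(\eta_0).
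\]
Then $\E^0[m_n\,|\,\eta_0]=0$ and
\[
p\cdot X_1-m_n=-\D u_n-\dv g_n(\eta_0).
\]
By Lemma~\ref{l.N}, we have $\cN(p\cdot X_1-m_n)\le6\|g_n\|$, and so $\|m_n-m_{n'}\|\le6\|g_n\|+6\|g_{n'}\|$. We define $p\cdot m$ to be the limit of $m_n$. The properties~\eqref{e.mart} follow from Lemma~\ref{l.N} and the bound $\|\dv g_n(\eta_0)\|\le2\|g_n\|$.

Let $M_n:=\sum_{j<n}m\circ\T^j$, which is a martingale with stationary increments. The distances traveled by the tagged particle in unit time intervals are identically distributed and square integrable. Therefore
\begin{equation}\label{e.close}
\lim_{n\to\infty}\frac1n\,\E^0\Big[\sup_{t\le n}|X_t-M_{\lfloor t\rfloor}|^2\Big]=0 .
\end{equation}
In particular, $\Dbar$ exists and $2\Dbar=\E^0[m\otimes m]$.

\smallskip
\emph{Step 2. Convergence.} A bounded $\T$-invariant functional of a stationary Markov process has the form $u(\eta_0)$ with $\D u=0$. By Proposition~\ref{p.lip}, almost surely, $u(\tau_x\eta_0)=u(\eta_0)$ for all $x\in\eta_0$. The ergodicity of $\mu$ implies that $u$ is constant. Thus the increments of $M$ are ergodic.

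We recall the martingale invariance principle~\cite[Theorem~VIII.3.33]{JS}. A sequence of discrete-time martingales converges to a Brownian motion with covariance $\Sigma$ if its predictable brackets converge in probability to $t\Sigma$ and the conditional Lindeberg condition holds in probability. For $\ep M_{\lfloor t/\ep^2\rfloor}$, both conditions follow from the ergodic theorem, with $\Sigma=2\Dbar$. By~\eqref{e.close}, the process $\ep X_{t/\ep^2}$ has the same limit.

\smallskip
\emph{Step 3. Nondegeneracy.} Suppose that $p\cdot\Dbar p=0$ for a unit vector $p$. Then $p\cdot m=0$, so $p\cdot X_1\in\cC$ by~\eqref{e.mart}. Given $\ep>0$, we can thus find a bounded $u$ with $C_\ep\|p\cdot X_1+\D u\|\le\frac14$. By Proposition~\ref{p.lip}, for large $R$, the expected number of $x\in\eta_0\cap B_R$ with $|p\cdot x|\ge R/2$ is at most $\ep R^d$. By the ergodic theorem, it is at least $cR^d$. This is a contradiction if $\ep<c$.
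\end{proof}

\subsection{The proof of Theorem~\ref{t.Fick}}

\begin{proof}[Proof of Theorem~\ref{t.Fick}]
The expectation of $\ep^d\sum_k\Phi(q^\ep_k)$ is $\rho\int\E^0[\Phi(x+\ep X_{\cdot/\ep^2})]\,dx$, which has the required limit by Theorem~\ref{t.BM}. It remains to compute the second moment.

Suppose that $\Phi$ vanishes on the paths starting outside $B_{r}$, and let $N$ be the number of particles starting in $B_{r/\ep}$. Let $\P_\ep$ be the probability measure obtained by weighting $\P$ by $N^2$ and then choosing two of these particles, $k$ and $l$, independently and uniformly. By the ergodic theorem, $\ep^{2d}\E[N^2]\to(\rho|B_r|)^2$, and $q_k^\ep(0)$ and $q_l^\ep(0)$ are asymptotically independent and uniform in $B_r$. It is thus enough to show that, under $\P_\ep$, the rescaled displacements of $k$ and $l$ converge to independent copies of $W$, independent of the starting points.

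\smallskip
\emph{Step 1. Reduction to the cross bracket.} Let $M^k$ and $M^l$ be the martingale $M$ as seen from the particles $k$ and $l$. Both are martingales for the filtration of the whole system, to which we add the choice of $(k,l)$ at time zero. By the Cauchy--Schwarz inequality, an event of $\P^0$-probability $y$ has $\P_\ep$-probability at most $Cy^{1/2}$ when seen from $k$ or from $l$. So the approximation in~\eqref{e.close}, the convergence of the two brackets and the Lindeberg condition all hold in $\P_\ep$-probability.

Suppose that the rescaled cross bracket tends to zero in probability. Then the martingale invariance principle gives convergence to two independent Brownian motions. Its hypotheses survive conditioning on any event at time zero whose probability is bounded below, and this gives the independence from the starting points.

\smallskip
\emph{Step 2. The cross bracket.} For $x,y\in\omega$, set $\Gamma(\omega,x,y):=\E_\omega[m^x\otimes m^y]$. We must show that, for each $t>0$,
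\begin{equation}\label{e.cross}
\ep^2\sum_{n<t/\ep^2}\big|\Gamma(\omega_n,q_k(n),q_l(n))\big|\longrightarrow0\qquad\text{in $\P_\ep$-probability.}
\end{equation}
Let $B:=B_{r'/\ep}$, with $r'$ large. With probability close to one, both particles stay in $B$, and $B$ contains at most $C\ep^{-d}$ particles at all the times $n$ in the sum. Here and below $C$ may depend on $(t,r,r')$. By stationarity, the expectation of~\eqref{e.cross} on this event is at most
\begin{equation}\label{e.crossstatic}
C\ep^{2d}\,\E\Big[\1_{\{\#(\omega\cap B)\le C\ep^{-d}\}}\sum_{x,y\in\omega\cap B}|\Gamma(\omega,x,y)|\Big].
\end{equation}

The variable $m$ is a function of the initial configuration and the clocks, and it has conditional mean zero given the former. For any $\delta\in(0,1)$, we can therefore find $b<\infty$ and a bounded $\tilde m$ with conditional mean zero and $\|m-\tilde m\|\le\delta$, which depends only on the initial configuration and the clocks of the pairs starting in $B_b$. By the Cauchy--Schwarz inequality, replacing $m$ by $\tilde m$ changes~\eqref{e.crossstatic} by at most $C\delta$.

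If $|x-y|>2b$, then $\tilde m^x$ and $\tilde m^y$ are independent and centered under $\P_\omega$. The expected number of the remaining pairs is at most $C_b\ep^{-d}$. Hence the upper limit of~\eqref{e.crossstatic} is at most $C\delta$, and~\eqref{e.cross} follows.
\end{proof}

\appendix

\section{The equilibrium dynamics}\label{s.app}

\subsection{Equilibrium estimates}
Let $f(q,v)\ge0$ and let $\mathcal M$ be the standard Gaussian measure on $\R^d$. Expanding $\prod_k(1+(e^{f(q_k,v_k)}-1))$ and using the bound on the correlation functions, we get
\begin{equation}\label{e.laplace}
\E\Big[\exp\Big(\sum_kf(q_k,v_k)\Big)\Big]\le\exp\Big(\Lambda\iint(e^f-1)\,dq\,\mathcal M(dv)\Big).
\end{equation}
The same bound holds under $\P^0$, with an extra factor $\Lambda/\rho$, if the tagged particle is left out of the sum.

Next, consider a cube of side $a>2$. Its partition function is at least $1+z(a-2)^d$ for every boundary condition, because a single particle at distance more than $1$ from the boundary has no energy. By the DLR equations, for any $n$ disjoint cubes of side $a$,
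\begin{equation}\label{e.void}
\P[\text{all $n$ cubes are empty}]\le\big(1+z(a-2)^d\big)^{-n}.
\end{equation}

\begin{lemma}\label{l.static}
Let $R\ge1$. Under both $\P$ and $\P^0$, the number $N$ of particles in any given ball of radius $R$ has exponential moment $E[e^N]\le e^{CR^d}$, and $N=0$ with probability at most $Ce^{-cR^d}$. Under $\P$, the annulus $B_R\setminus B_{R/2}$ contains at least $cR^d$ particles except with probability $Ce^{-cR^d}$. Finally, for every $\lambda>0$,
\begin{equation}\label{e.Psimoment}
\E\big[e^{\lambda\Psi_R}\big]\le C_\lambda R^d .
\end{equation}
\end{lemma}

\begin{proof}
The exponential moment of $N$ follows from~\eqref{e.laplace}. So does~\eqref{e.Psimoment}, since the sum in~\eqref{e.Psi} varies by a bounded factor when $x$ ranges over a unit cube.

For a large fixed $a$, the bound~\eqref{e.void} shows that half or more of $n$ disjoint cubes are empty with probability at most $2^{-n}$. This gives the lower bounds on the number of particles under $\P$. The bound for an empty ball passes to $\P^0$ by the definition of $\P^0$ and the Cauchy--Schwarz inequality, after reducing the radius by $\sqrt d$.
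\end{proof}

\begin{lemma}\label{l.apriori}
Consider any random family of trajectories such that $|\dot q_k|\le|v_k|$ and $\omega_t$ has law $\mu$ for every $t$. Let $R\geq 1$ and $0<t_*\le A\le R/2$. Then, for every $\lambda>0$,
\begin{equation}\label{e.Psitime}
\E\Big[\exp\Big(\frac\lambda{t_*}\int_0^{t_*}\Psi_R(\omega_t)\,dt\Big)\Big]\le C_\lambda R^d .
\end{equation}
Moreover, except with probability $CR^d\exp(-A^2/4t_*^2)$,
\begin{equation}\label{e.displacement}
\sup_{t\le t_*}|q_k(t)-q_k(0)|\le A\big(1+|q_k(0)|/R\big)\qquad\text{for every }k .
\end{equation}
When~\eqref{e.displacement} holds, we have, for $t\le t_*$, every $k$ starting in $B_R$ and every $l$,
\begin{equation}\label{e.separation}
|q_k(t)-q_l(t)|\ge\tfrac12|q_k(0)-q_l(0)|-4A .
\end{equation}
\end{lemma}

\begin{proof}
The bound~\eqref{e.Psitime} follows from~\eqref{e.Psimoment} and Jensen's inequality.

For an integer $n\ge1$, let $L_{k,n}$ be the length traveled by particle $k$ inside $B_{2nR}$ during $[0,t_*]$. By Jensen's inequality,
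\[
\E\Big[\sum_k\big(e^{L_{k,n}^2/4t_*^2}-1\big)\Big]
\le\frac1{t_*}\int_0^{t_*}\E\Big[\sum_{q_k(t)\in B_{2nR}}e^{|v_k(t)|^2/4}\Big]\,dt\le C(nR)^d .
\]
A particle with $(n-1)R\le|q_k(0)|<nR$ which violates~\eqref{e.displacement} has $L_{k,n}\ge nA$. Markov's inequality and a sum over $n$ give the stated probability. The bound~\eqref{e.separation} follows from the triangle inequality, since $|q_l(0)|\le R+|q_k(0)-q_l(0)|$.
\end{proof}

\subsection{Construction of the dynamics}
For $\ell\ge1$, let $\chi_\ell\in C_c^\infty(B_{2\ell})$ take values in $[0,1]$ and equal $1$ on $B_\ell$. The \emph{cut-off dynamics} of radius $\ell$ is
\begin{equation}\label{e.cutoff}
\dot q_k=\chi_\ell(q_k)v_k,\qquad\dot v_k=\chi_\ell(q_k)F_k+\nabla\chi_\ell(q_k),
\end{equation}
together with the exchanges of the pairs having at least one particle in $\{\chi_\ell>0\}$.

Only the finitely many particles in $\{\chi_\ell>0\}$ move, and they stay in this set. Given the initial configuration, the forces on them and the total exchange rate are bounded. So the evolution is uniquely determined by $\omega$ and the clocks.

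Condition on the number of moving particles and on the positions of the others. The law of the moving particles then has density proportional to $e^{-H}$, where $H$ is their total energy. The product of $e^{-H}$ with the vector field~\eqref{e.cutoff} is divergence free, and the corresponding differential operator changes sign when the velocities are reversed. The exchanges are symmetric with respect to $\mu$. Hence the cut-off dynamics preserves $\mu$, and its law is invariant under the reversal of time and velocities.

\begin{proposition}\label{p.dynamics}
There is a unique adapted solution of~\eqref{e.newton}--\eqref{e.noise} such that $\omega_t$ has law $\mu$ for every $t$. It is a translation-covariant function of the initial configuration and the clocks. It is a stationary Markov process, its law is invariant under the reversal of time and velocities, and it is ergodic under spatial translations. Along a sequence $\ell\to\infty$, almost surely, each trajectory of the cut-off dynamics converges locally uniformly in time to that of the solution, and the configuration at time $1$ converges vaguely.
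\end{proposition}

\begin{proof}
\emph{Step 1. Stability.} Call a process \emph{$\ell$-admissible} if it satisfies the hypotheses of Lemma~\ref{l.apriori}, is adapted to a filtration for which the clocks are Poisson, and each of its particles obeys \eqref{e.newton}--\eqref{e.noise} while in $B_\ell$. Consider two such processes, $(q,v)$ and $(q',v')$, with the same filtration, initial configuration and clocks. Set
\[
\Delta_k:=\min\big(1,|q_k-q'_k|+|v_k-v'_k|\big),\qquad
a_k:=\big(1+\ell^{-\frac12}|q_k(0)|\big)^{-2d-1},
\]
and
\[
Z(t):=\sum_{|q_k(0)|\le\ell/2}a_k\Delta_k(t),\qquad Z_{\rm out}:=\sum_{|q_k(0)|>\ell/2}a_k .
\]
We claim that, for every $t_*>0$,
\begin{equation}\label{e.stability}
\P\Big[\sup_{t\le t_*}Z(t)>\ell^{-\frac14}\Big]\le C(t_*)\,\ell^{-\frac18}.
\end{equation}

We may assume that $\ell$ is large. We stop at the first time when either process violates~\eqref{e.displacement} with $R=\ell$ and $A=\ell^{1/2}$. By Lemma~\ref{l.apriori}, the probability that this happens before $t_*$ is negligible. Until then, the particles counted in $Z$ stay in $B_\ell$.

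Put $b_{kl}:=(1+|q_k-q_l|)^{-3d-2}+(1+|q'_k-q'_l|)^{-3d-2}$. The forces exerted by $l$ on $k$ in the two processes differ by at most $Cb_{kl}(\Delta_k+\Delta_l)$, and so do the exchange rates of the pair. An exchange made by only one process increases $\Delta_k$ by at most $1$. An exchange made by both has rate at most $Cb_{kl}$ and increases $\Delta_k$ by at most $\Delta_l$. The predictable drift of $\Delta_k$ is therefore at most
\[
\Delta_k+C\sum_lb_{kl}(\Delta_k+\Delta_l).
\]
By~\eqref{e.separation}, we have $a_k\le Ca_l(1+|q_k-q_l|)^{2d+1}$, and likewise for $q'$. Summing over $k$, we see that the drift of $Z$ is at most $\Theta(t)(Z+Z_{\rm out})$, where $\Theta(t):=C(1+\Psi_\ell(\omega_t)+\Psi_\ell(\omega'_t))$. For $q_l\notin B_\ell$, we used here that projecting $q_l$ onto $\overline{B_\ell}$ decreases its distance to every point of $B_\ell$.

Thus the stopped process $\exp(-\int_0^t\Theta)\,(Z(t)+Z_{\rm out})$ is a nonnegative supermartingale. Its initial expectation is $\E[Z_{\rm out}]\le C\ell^{-1/2}$, so its supremum exceeds $\ell^{-3/8}$ with probability at most $C\ell^{-1/8}$. By~\eqref{e.Psitime} with $\lambda$ large, we have $\exp(\int_0^{t_*}\Theta)\le\ell^{1/8}$ except with probability $C(t_*)\ell^{-1}$. This proves~\eqref{e.stability}.

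\smallskip
\emph{Step 2. Existence.} The cut-off dynamics of radii $\ell$ and $2\ell$ are both $\ell$-admissible. By~\eqref{e.stability} and the Borel--Cantelli lemma, every trajectory converges locally uniformly along $\ell=2^n$, almost surely.

Lemma~\ref{l.apriori} holds uniformly in $\ell$. So, uniformly in $\ell$, particles which start far away are unlikely to visit a given bounded region, or to exchange velocities with a particle in it, before time $t_*$. It follows that the configurations converge vaguely in probability at each time, and at time $1$ almost surely along a subsequence. In particular $\omega_t$ has law $\mu$, and the equations~\eqref{e.newton} pass to the limit.

The limiting positions are continuous and adapted. Almost surely, therefore, no mark is equal to the corresponding rate, and the exchange rule passes to the limit as well. So does the invariance under reversal.

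\smallskip
\emph{Step 3. The remaining properties.} Any solution with marginals $\mu$ is $\ell$-admissible for every $\ell$, so~\eqref{e.stability} gives uniqueness. In particular, the limit does not depend on the center of the cut-off. Defining the solution as the common limit for almost every center makes it a translation-covariant function of $\omega$ and the clocks. Uniqueness, applied to the process restarted at a fixed time, gives the Markov property and hence stationarity.

Finally, a bounded functional $H$ can be approximated in $L^2(\P)$ by functionals $\tilde H$ which depend only on $\omega$ and the clocks of the pairs starting in a bounded set. Distant translates of $\tilde H-\E[\tilde H\,|\,\omega]$ are orthogonal. If $H$ is translation invariant, averaging over translations therefore shows that $H=\E[H\,|\,\omega]$. This is constant by~(A3).
\end{proof}

\end{document}
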